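\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}
\newtheorem{lettercor}[letterthm]{Corollary}

\newenvironment{pf}{\par\medskip\noindent{\em Proof. }}{\hfill $\square$\par\medskip}
\newenvironment{pfof}[1]{\par\medskip\noindent{\em Proof of #1. }}{\hfill $\square$\par\medskip}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Hom}{\operatorname{Hom}}

\title{Profinite recognition of aspherical 3-manifold groups}
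\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $M$ be a closed, aspherical 3-manifold. We prove that every finitely generated, residually finite group with the same finite quotients as $\pi_1(M)$ is the fundamental group of a closed, aspherical 3-manifold. For orientable $M$ it follows that there are only finitely many such groups, and that $\pi_1(M)$ is the only one if $M$ is a graph manifold whose JSJ graph is not bipartite.
\end{abstract}

The \emph{genus} of a finitely generated, residually finite group $\Gamma$ is the set of isomorphism classes of finitely generated, residually finite groups with the same finite quotients as $\Gamma$ or, equivalently, with the same profinite completion. If the genus has one element then $\Gamma$ is \emph{absolutely profinitely rigid}. This paper is about the genus of a 3-manifold group.

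A good deal is known about how 3-manifold groups compare with each other. Wilton and Zalesskii \cite{WZ10} showed that the JSJ decomposition passes to the profinite completion, and later that the completion detects both the geometry and the JSJ decomposition \cite{WZ17,WZ19}. Wilkes classified Seifert-fibred manifolds and graph manifolds by their finite quotients \cite{Wi17,Wi18}.\footnote{For us, a graph manifold is closed and is not itself geometric.} Liu \cite{Liu} proved that the finite quotients determine a hyperbolic 3-manifold up to finitely many possibilities. Xu extended this to all closed, orientable 3-manifolds \cite{Xu25}, and has recently removed the ambiguity in the hyperbolic case \cite{Xu26}.

All of these comparisons assume that both groups are 3-manifold groups. It is much harder to control an arbitrary group in the genus, which is not known in advance to be finitely presented, to be linear or to act on a tree. Bridson, McReynolds, Reid and Spitler \cite{BMRS} used arithmetic methods to prove that certain hyperbolic 3-manifold groups are absolutely profinitely rigid, and there are also Seifert-fibred examples \cite{BRS}. As far as we know, the genus has not been determined for any aspherical 3-manifold that is not geometric. Our main theorem removes the assumption for all closed, aspherical 3-manifolds.

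\begin{letterthm}\label{t:main}
Let $M$ be a closed, aspherical 3-manifold and let $G$ be a finitely generated, residually finite group with $\wh G\cong\wh{\pi_1(M)}$. Then $G$ is the fundamental group of a closed, aspherical 3-manifold.
\end{letterthm}

One cannot conclude that $G\cong\pi_1(M)$, as there are counterexamples among torus bundles \cite{Fu}, Seifert-fibred manifolds \cite{He} and graph manifolds \cite{Wi18}. We do not treat connected sums or manifolds with boundary; either case would include Remeslennikov's question about the genus of a free group.

Theorem \ref{t:main} makes the comparisons above absolute. From \cite{Xu25} we obtain the following.

\begin{lettercor}\label{c:finite}
The fundamental group of a closed, orientable, aspherical 3-manifold has finite genus.
\end{lettercor}

Likewise, the lists in \cite{Wi17,Wi18} give the whole genus of a closed, orientable Seifert-fibred or graph manifold. In particular, we have the next corollary.

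\begin{lettercor}\label{c:rigid}
If $M$ is an orientable graph manifold whose JSJ graph is not bipartite then $\pi_1(M)$ is absolutely profinitely rigid.
\end{lettercor}

In the same way, absolute rigidity follows from \cite{Wi17} for closed, orientable, aspherical Seifert-fibred manifolds not modelled on $\mathbb{H}^2\times\mathbb{R}$, and from \cite{WZ17,Xu26} for closed, orientable hyperbolic manifolds.

The proof of Theorem \ref{t:main} rests on a way of carrying Poincar\'e duality from the profinite completion down to the discrete group. Its first application is to fibrations. By a \emph{surface group} we always mean the fundamental group of a closed, orientable surface of genus at least two.

\begin{letterthm}\label{t:surface}
Let $G$ be finitely generated and residually finite, and let $\phi:G\to\Z$ be an epimorphism. If the kernel of $\wh\phi:\wh G\to\wh\Z$ is isomorphic to the profinite completion of a surface group $\pi$ then $\ker\phi\cong\pi$.
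\end{letterthm}

The kernel is not assumed to be finitely generated. The case of a direct product says that $\pi$ is alone in its genus. Jaikin-Zapirain and Morales \cite{JM} proved this among groups of cohomological dimension two with vanishing second $L^2$-Betti number.

If $M$ has a hyperbolic piece then it is virtually fibred, and in Section \ref{s:fibred} we find a homomorphism to which Theorem \ref{t:surface} applies. Many graph manifolds are not virtually fibred, and they need a different argument, which occupies Section \ref{s:graph}. There we kill the $n$th powers of the Seifert fibres. The resulting quotients retain enough duality modulo two to show that the corresponding quotients of $G$ act on trees. The Rips machine bounds these actions independently of $n$, and in the limit $G$ acquires a JSJ decomposition.

\section{The profinite topology}

\subsection{Basic notions}

Let $\Gamma$ and $G$ be finitely generated, residually finite groups, with a fixed identification $\wh G=\wh\Gamma$. Their subgroups of finite index correspond, and corresponding subgroups again have the same completion. A representation of either group on a finite module, or on a finitely generated $\Z_p$-module, extends continuously to the completion, and so do its 1-cocycles. Hence $G$ and $\Gamma$ have the same first cohomology with such coefficients, and the same first homology with finite coefficients. For finite $V$, the map $H^2(\wh G,V)\to H^2(G,V)$ is injective \cite[I.2.6]{Se}. We often use the fact that finitely generated profinite groups are Hopfian.

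A group is \emph{good} if it has the same cohomology as its completion with all finite coefficients. The fundamental group of a closed, aspherical 3-manifold is good (see \cite{WZ10,AFW}), so its completion is torsion-free. In the orientable case it is also conjugacy separable \cite{HWZ}.

\begin{defn}
A \emph{nodal group} is a free product of finitely many surface groups and infinite cyclic groups.
\end{defn}

Nodal groups are good, hyperbolic, virtually special and subgroup separable. Their lower central quotients are torsion-free \cite{La}.

\subsection{Subgroups of profinite completions}

We refer to \cite{Ri} for profinite trees. By \cite[Theorem A]{WZ10}, the completion of the fundamental group of a closed, orientable, irreducible 3-manifold is the profinite fundamental group of the graph of completions of the JSJ vertex and edge groups. We shall also need the following results.

\begin{thm}[Wilton, Zalesskii \cite{WZ19,WZ17}]\label{t:WZ}
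\mbox{}
\begin{enumerate}
\item Let $\Gamma$ be the fundamental group of a closed, orientable, aspherical manifold of dimension $n=2$ or $3$. If $\wh\Gamma$ acts on a profinite tree with edge stabilizers of cohomological dimension less than $n-1$ then it fixes a vertex.
\item If $\Lambda$ is torsion-free, hyperbolic and virtually special then every finitely generated pro-$p$ subgroup of $\wh\Lambda$ is free pro-$p$.
\end{enumerate}
\end{thm}

\begin{thm}[Boggi, Zalesskii \cite{BZ}]\label{t:BZ}
Let $\Lambda$ be virtually a nodal group. The inclusion $\Lambda\to\wh\Lambda$ induces a bijection on conjugacy classes of finite $p$-subgroups. The centralizer and normalizer in $\wh\Lambda$ of a finite $p$-subgroup of $\Lambda$ are the closures of its centralizer and normalizer in $\Lambda$.
\end{thm}

\section{Fractions over group algebras}\label{s:fractions}

\subsection{Specialization}

For a bi-ordered group $K$ and a field $k$, let $k((K))$ be the Mal'cev--Neumann division ring of series with well-ordered support.

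\begin{thm}[Jaikin-Zapirain \cite{JZ21}; see also \cite{EL}]\label{t:universal}
Let $K$ be a countable, residually torsion-free nilpotent group and $k$ a field. The group algebra $kK$ embeds in a division ring $\D$, which it generates, with the following properties.
\begin{enumerate}
\item For every bi-ordering of $K$, the inclusion $kK\to k((K))$ extends to $\D$.
\item The rank over $\D$ of a matrix over $kK$ is at least the rank of its image under any homomorphism from $kK$ to a division ring.
\item Let $(N_c)$ be a descending chain of normal subgroups with trivial intersection and poly-$\Z$ quotients, and let $\D_c$ be the Ore field of fractions of $k[K/N_c]$. A matrix over $kK$ has the same rank over $\D$ as over $\D_c$ for all large $c$.
\end{enumerate}
\end{thm}

Item 2 says that $\D$ is the universal field of fractions, so automorphisms of $K$ extend to $\D$. Given a chain as in item 3, consider the square matrices over $kK$ that become invertible over $\D_c$. The entries of their inverses form a local subring $\cO_c\subset\D$ with residue field $\D_c$. Each $x\in\D$ lies in $\cO_c$ for all large $c$, and we write $x_c$ for its residue. If $x\neq0$ then $x_c\neq 0$ for large $c$.

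For the rest of this section $k=\F_2$, and $K$ is a countable, residually nilpotent group whose nilpotent quotients $Q_c=K/\gamma_{c+1}K$ are finitely generated and torsion-free. We use the lower central series as our chain, and write $A=kK$ and $B_c=kQ_c$.

Fix an epimorphism $K\to\Z^3$ and elements $u,v,t$ that map to the three standard basis vectors. Let $K^0$ be the kernel of the coordinate dual to $t$, and let $\D^0$ be the division subring that it generates. Then $\D$ is the field of fractions of the skew Laurent polynomial ring $\cL=\D^0[t^{\pm1}]$. We define $B_c^0\subset B_c$ and $\cL_c\subset \D_c$ in the same way. Finally, let $W\subset\D$ be one of the two left modules
\[
A\qquad\text{and}\qquad A(u-1)^{-1}+A(v-1)^{-1},
\]
and let $W_c$ be its image in $\D_c$.

The next lemma says that a fraction without poles is a polynomial. The use of two opposite expansions is suggested by Kielak's work on fibring \cite{Ki}, and rings like $\mathcal N_c$ below appear in \cite{EL,FK}.

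\begin{lem}\label{l:poles}
Let $x\in\D$.
\begin{enumerate}
\item If $x_c\in B_c$ for all large $c$ then $x\in A$.
\item If $x_c\in\cL_c$ for all large $c$ then $x\in\cL$.
\item If $x_c\in W_c$ for all large $c$ then $x\in W$.
\end{enumerate}
\end{lem}
\begin{pf}
(1) Order $K$ and all the $Q_c$ lexicographically, using orderings of the lower central factors. Let $\mathcal N_c\subset k((K))$ be the subring of series whose support meets each fibre of $K\to Q_c$ in a finite set. These rings increase with $c$, and summing over the fibres gives homomorphisms $\mathcal N_c\to k((Q_c))$.

Consider the elements $y\in\D$ such that, for all large $c$, the expansion of $y$ lies in $\mathcal N_c$ and projects to the expansion of $y_c$. They form a subring containing $A$. If such a $y$ is non-zero then, for large $c$, its leading term $h$ is alone in its fibre. So $y=h(1+y')$, where the support of $y'$ has strictly positive image in $Q_c$, and the geometric series in $y'$ lies in $\mathcal N_c$ by Neumann's lemma. The subring is therefore closed under inversion, and is the whole of $\D$.

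It follows that the coefficient of any $h\in K$ in the expansion of $x$ is equal, for large $c$, to the coefficient of the image of $h$ in $x_c\in B_c$. The same holds for the opposite ordering, so the two expansions of $x$ coincide. Their support is well ordered in both directions, and so is finite.

(2) Write $x=P^{-1}P'$ with $P,P'\in\cL$. Division gives $P'=Px'+P''$, where the span of $P''$ in $t$ is less than that of $P$. For large $c$, specialization preserves these spans and $P''_c\in P_c\cL_c$. Hence $P''=0$.

(3) We may assume that $W\neq A$. Apply (2) to $x(u-1)$, with $u$ in the role of $t$, and let $b$ be the constant remainder of $x(u-1)$ on right division by $u-1$. Then $b_c\in B_c$ for large $c$, so $b\in A$. Now (1) applies to $(x-b(u-1)^{-1})(v-1)$.
\end{pf}

\subsection{Descent of cocycles}

Let $\wh B_c=k[[\wh Q_c]]$. Finitely generated modules over the Noetherian ring $B_c$ are residually finite \cite{Ja}. Hence completion is exact on such modules, and $\wh B_c$ is faithfully flat over $B_c$ on both sides.

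The group $\wh Q_c$ is the product of a poly-$\Z_2$ group and a group of odd order. So $\wh B_c$ is a product of \emph{blocks} $R$, each a matrix ring over the completed group algebra of the first factor over a finite field. That algebra is a Noetherian domain, so $R$ has a simple Artinian ring of fractions $\wt R$. Let $\wt B_c$ be the product of the $\wt R$. By flatness, non-zero elements of $B_c$ are invertible in $\wt B_c$, so $\wt B_c$ contains both $\wh B_c$ and $\D_c$. By faithful flatness,
\begin{equation}\label{e:flat}
\wh B_cP\cap\D_c=P
\end{equation}
for every finitely generated left $B_c$-module $P\subset\D_c$, and $\wh B_cP$ is the completion of $P$. The same holds for right modules. We write $\wh W_c=\wh B_cW_c$.

\begin{prop}\label{p:descent}
Let $z:K\to\D$ be a cocycle. Suppose that, for all large $c$, it takes values in $\cO_c$ and $z_c$ is cohomologous in $\wt B_c$ to a cocycle $y_c:K\to\wh W_c$. Then there is a cocycle $z':K\to W$ such that $z'_c$ is cohomologous to $y_c$ in $\wh W_c$ for all large $c$.
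\end{prop}
\begin{pf}
Subtracting a coboundary, we may assume that $z(t)=0$. Fix a large $c$, and write $B$ for $B_c$. Let $W^0$ be the $B^0$-span of the given generators of $W_c$. Since $\wh B=(t-1)\wh B\oplus\wh B^0$, we may change $y_c$ by a coboundary in $\wh W_c$ so that $\beta=y_c(t)$ lies in $\wh B^0W^0$. Then
\begin{equation}\label{e:gauge}
y_c(h)=z_c(h)+(h-1)(t-1)^{-1}\beta\qquad(h\in K).
\end{equation}

Choose a non-zero $d\in B^0$ with $W^0d\subset B^0$, and consider the right module $P=B+(u-1)(t-1)^{-1}B$. If $a\in B$ and $(u-1)(t-1)^{-1}a\in B$ then $t-1$ divides $a$ on the left in $\cL_c$, and hence in $B$. So $P/B\cong B/(t-1)B\cong B^0$, and $P\wh B/\wh B\cong\wh B^0$. By (\ref{e:gauge}), $z_c(u)d$ lies in $P\wh B$ and its class in $\wh B^0$ is $\beta d$. By (\ref{e:flat}) it lies in $P$. Therefore $\beta d\in B^0$ and $y_c(u)d\in B$.

It follows that $x=(t-1)(u-1)^{-1}z(u)$ satisfies $x_c\in(t-1)\cL_c+\beta$, where $\beta$ is a constant of $\cL_c$. This holds for every large $c$. By Lemma \ref{l:poles} (2) we can write $x=(t-1)x'+b$ with $x'\in\cL$ and $b\in\D^0$, and then $b_c=y_c(t)$ for all large $c$. Put
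\[
z'(h)=z(h)+(h-1)(t-1)^{-1}b.
\]
Then $z'_c=y_c$ takes values in $\wh W_c\cap\D_c=W_c$, and $z'$ takes values in $W$ by Lemma \ref{l:poles} (3).
\end{pf}

\section{Surface groups}

In this section $G$ and $\phi$ are as in Theorem \ref{t:surface}, and $\pi$ has genus $g$. We write $K=\ker\phi$ and $G=K\rtimes\langle s\rangle$. The group $K$ is dense in $\Pi=\ker\wh\phi\cong\wh\pi$. If a homomorphism from $K$ to a finite group is invariant under a power of $s$ then it extends to a subgroup of finite index in $G$, and so extends continuously to $\Pi$. The augmentation ideal of $K$ is a finitely generated $G$-module, with $s$ acting by conjugation.

\subsection{The first homology of the kernel}

\begin{lem}\label{l:finite}
Every cocycle from $K$ to a finite $\Pi$-module extends continuously to $\Pi$. Moreover, $H_1(K)\cong\Z^{2g}$, and $Q_c=K/\gamma_{c+1}K$ is a finitely generated, torsion-free group with the same completion as $\pi/\gamma_{c+1}\pi$.
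\end{lem}
\begin{pf}
Let $V$ be a finite $\Pi$-module, and choose $m>0$ so that the action on $V$ is invariant under $s^m$. The compact group $Z^1(K,V)$ is dual to a finitely generated $\Z[s^{\pm m}]$-module. Such modules are residually finite, so the periodic cocycles are dense. They extend to $\Pi$, so they are finite in number. Hence every cocycle is periodic.

The finitely generated $\Z[s^{\pm1}]$-module $H_1(K)$ therefore embeds in its completion, which is $H_1(\Pi)=\wh\Z^{2g}$. By generic freeness it becomes free after inverting one integer, so its rank is $2g$. The characteristic polynomials of $s^{\pm1}$ then have coefficients in $\Q\cap\Z_p$ for every $p$. So $H_1(K)$ is finitely generated, and hence so is $Q_c$. Homomorphisms from $Q_c$ to finite groups are now periodic, and the last assertion follows.
\end{pf}

Let $K'$ be the image of $K$ in the maximal pro-2 quotient of $\Pi$. As the groups $Q_c$ are residually 2, we have $K'=K/\bigcap_c\gamma_cK$. We apply Section \ref{s:fractions} to $K'$, so that $A=kK'$. Let $I$ be the augmentation ideal of $kK$.

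\begin{lem}\label{l:rank}
For all large $c$, the module $\cO_c\otimes_KI$ is free of rank $2g-1$.
\end{lem}
\begin{pf}
Choose $r$ generators of $I$ over $kG$. Since $k\otimes_KI=H_1(K,k)$ is finite, there are $r$ relations between them whose translates under $\langle s\rangle$ are linearly independent after applying the augmentation $kK\to k$. By Theorem \ref{t:universal} (2), these translates are independent over $\D$. So $\D\otimes_KI$ is a finitely generated torsion module over the principal ideal domain $\D[s^{\pm1}]$, and has finite dimension $d$.

Choose a basis $m_1,\ldots,m_d$ from $I$. Finitely many equations express the $r$ generators and the elements $s^{\pm1}m_j$ in this basis, and they hold over $\cO_c$ for large $c$. As $\cO_c$ is invariant under $s$, the $m_j$ then form a basis of $\cO_c\otimes_KI$. This argument applies to any $s$-invariant chain as in Theorem \ref{t:universal} (3).

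To compute $d$ we use a second chain. Let $(\Pi_i)$ be the mod-2 derived series of $\Pi$, and let $K_i=K\cap\Pi_i$. Lemma \ref{l:finite} applies to $K_i\rtimes\langle s\rangle$, so $H_i=H_1(K_i)$ is free abelian of finite rank. Since $[K_i,K_i]\subset K_{i+1}$, the groups $K/[K_i,K_i]$ are poly-$\Z$. They are residually 2, and they separate the elements of $K'$. The previous paragraph and Shapiro's lemma give, for large $i$,
\[
\dim H_1(K_i,k(H_i))=(d-1)[K:K_i],
\]
where $k(H_i)$ is the field of fractions of $kH_i$.

Let $I_i$ be the augmentation ideal of $kK_i$. By Hall's generic freeness lemma (see \cite[Theorem C]{Ro}) there is a non-zero $a\in kH_i$ such that $kH_i\otimes_{K_i}I_i$ becomes free after inverting all the conjugates $s^j(a)$. We may assume that $a$ has augmentation zero. If $q$ is a large power of two then the support of $a$ embeds in $H_i/(q-s)H_i$, which has odd order. So this group has a character $\chi$ over $\overline{\F}_2$ with $\chi(a)\neq0$. Then $\chi\neq1$, and $\chi(s^j(a))=\chi(a)^{q^j}\neq0$ for all $j$. The dimension above is therefore equal to $\dim H_1(K_i,\chi)$, which is $(2g-2)[K:K_i]$ by Lemma \ref{l:finite}.
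\end{pf}

\subsection{Duality}

By Lemma \ref{l:finite} and dimension shifting, $H^2(\Pi,k)\to H^2(K,k)$ is injective. So there is a 2-cycle $\sigma$ of $K$, with coefficients in $k$, that maps to the fundamental class of $\Pi$.

\begin{lem}\label{l:theta}
There is a class $\theta\in H^2(K',A)$, invariant under right multiplication by $K'$, such that $\theta\cap\sigma=1$ in $H_0(K',A)=k$.
\end{lem}
\begin{pf}
Let $c$ be large and let $R$ be a block of $\wh B_c$. Consider the maps
\begin{equation}\label{e:three}
H^1(\Pi,R)\otimes_R\wt R\to H^1(K,\wt R)\stackrel{\cap\sigma}{\longrightarrow}H_1(K,\wt R)\to H_1(\Pi,R)\otimes_R\wt R.
\end{equation}
The composition is an isomorphism, by Poincar\'e duality for $\Pi$. The two middle terms are isomorphic to $\wt R^{2g-2}$, by Lemma \ref{l:rank} and its mirror image. The first term is $H^1(\pi,\wt R)$, whose length is at least that of $\wt R^{2g-2}$. So all three maps are isomorphisms.

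This has two consequences. First, the cap product is an isomorphism over $\D_c$, hence between the free modules $H^1(K,\cO_c)$ and $H_1(K,\cO_c)$, and hence over $\D$. Second, every cocycle $K\to\D$ factors through $K'$, because continuous cocycles with values in the principal block factor through the maximal pro-2 quotient of $\Pi$.

Fix an epimorphism $K'\to\Z^3$, and call an element \emph{basic} if it maps to a standard basis vector. Let $u,v$ be basic elements of $K$ with different images, and let $W=A(u-1)^{-1}+A(v-1)^{-1}$. There is an exact sequence
\begin{equation}\label{e:W}
0\to A\to A^2\to W\to0,\qquad 1\mapsto(u-1,v-1).
\end{equation}
Indeed, if $a(u-1)^{-1}=b(v-1)^{-1}$ then $u-1$ divides $a$ on the right as a Laurent polynomial in $u$, and hence in $A$. The same holds over $B_c$ and $\wh B_c$. With the convention that $\partial([h]\otimes w)=(h-1)w$, the chain
\[
\xi=[u]\otimes(u-1)^{-1}+[v]\otimes(v-1)^{-1}
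\]
is a cycle with coefficients in $W$. The connecting homomorphism of (\ref{e:W}) sends it to $1\in k$.

Let $z:K\to\D$ be a cocycle with $z\cap\sigma=\xi$, and let $y_c:\Pi\to\wh W_c$ be a continuous cocycle Poincar\'e dual to $\xi$. By (\ref{e:three}), $z_c$ and $y_c$ are cohomologous in $\wt B_c$ for large $c$. Proposition \ref{p:descent} gives a cocycle $z':K'\to W$ whose specializations are dual to $\xi$ in $\Pi$. Let $\theta(u,v)\in H^2(K',A)$ be its image under the connecting homomorphism. By exactness, $\theta(u,v)$ is annihilated by $u-1$ and $v-1$. By naturality, $\theta(u,v)\cap\sigma=1$.

Basic elements generate $K'$, so by symmetry it suffices to show that $\theta(u,v)$ depends only on $u$. It is the image, under a connecting homomorphism, of the class of $z'$ with coefficients in $W/A(v-1)^{-1}\cong A/A(u-1)$. This class specializes to the Poincar\'e dual of $[u]\otimes1$, which does not involve $v$.

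So let $y:K'\to A/A(u-1)$ be a cocycle that becomes the coboundary of some $w_c\in\wh B_c/\wh B_c(u-1)$ for every large $c$. We must show that $y$ is a coboundary. Choose $t$ as in Section \ref{s:fractions}. After subtracting a coboundary, $y(t)$ has degree zero in $t$. Now
\[
\wh B_c/\wh B_c(u-1)=k[[\overline{\langle t\rangle}]]\,\wh\otimes\,\bigl(\wh B^0_c/\wh B^0_c(u-1)\bigr).
\]
On this module $t-1$ is injective, and its image contains no non-zero element of degree zero. So $w_c=0$ and $y_c=0$. As $u$ has infinite order in $Q_1$, distinct cosets of $\langle u\rangle$ in $K'$ remain distinct in $Q_c$ for large $c$. Hence $y=0$.
\end{pf}

\subsection{Proof of Theorem \ref{t:surface}}

We use the following characterization of surface groups.

\begin{thm}[Bowditch \cite{Bo}]\label{t:Bowditch}
If a group $L$ is of type $FP_2$ over a field $k$, and $H^2(L,kL)$ has a one-dimensional invariant subspace, then $L$ is virtually the fundamental group of a closed, aspherical surface.
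\end{thm}

\begin{pfof}{Theorem \ref{t:surface}}
We work in the bar resolution of $K'$, and represent the class of Lemma \ref{l:theta} by a cocycle $\theta$. The 0-chain $a=\theta\cap\sigma\in A$ has augmentation one. For each $h\in K'$ there is a 1-cochain $\eta_h$ with $\delta\eta_h=\theta\cdot(h-1)$, and so
\begin{equation}\label{e:eta}
\partial(\eta_h\cap\sigma)=a(h-1).
\end{equation}
Let $L\subset K'$ be a finitely generated subgroup that supports $\sigma$ and $a$, and let $I_L$ be its augmentation ideal. The left-hand side of (\ref{e:eta}) lies in $I_LA$, and $a\in1+I_L$. So $h-1\in I_LA$, which means that $h\in L$. Thus $K'$ has a finite generating set $S$.

The pro-2 completion of $K'$ is that of $\pi$, which is freely indecomposable. Since $K'$ is residually 2, torsion-free and non-cyclic, it is one-ended. That is, $H^1(K',A)=0$.

Let $P$ be a direct product of copies of $A$. Any class in $H_1(K',P)$ is represented by a chain $\xi=\sum_{h\in S}[h]\otimes w_h$ with $\sum(h-1)w_h=0$. Then $z=\sum\eta_hw_h$ is a cocycle. Choose a 1-chain $\beta$ with $\partial\beta=a-1$. By (\ref{e:eta}) and the vanishing of $H_1(K',A)$, the chains $\eta_h\cap\sigma$ and $[h]\otimes1+\beta\cdot(h-1)$ differ by a boundary. So $z\cap\sigma$ is homologous to $\xi$. But $H^1(K',P)=0$, and so $H_1(K',P)=0$. By the Bieri--Eckmann criterion \cite{BE}, $K'$ is of type $FP_2$ over $k$.

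By Theorem \ref{t:Bowditch}, the torsion-free group $K'$ is the fundamental group of a closed surface. Its abelianization is $\Z^{2g}$, so $K'\cong\pi$. Homomorphisms from $K'$ to finite groups are periodic, so $K\to K'$ extends to an epimorphism $\Pi\to\wh{K'}$. This is injective by the Hopf property, and so $K=K'$.
\end{pfof}

\section{Fibred manifolds}\label{s:fibred}

Let $M$ be a closed, orientable surface bundle with fibre of genus at least two and $b_1(M)\geq3$. Write $\Gamma=\pi_1(M)=\pi\rtimes\langle t\rangle$, and let $\phi_0:\Gamma\to\Z$ be the projection. After passing to a cyclic cover, the monodromy $f$ preserves each piece $S_v$ of its Nielsen--Thurston decomposition, and restricts there to the identity or to a pseudo-Anosov map. The mapping tori of these restrictions are the Seifert-fibred and hyperbolic pieces of $M$. We denote their fundamental groups by $\Gamma_v$.

\begin{thm}\label{t:fibred}
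Let $M$ be as above. If $G$ is finitely generated and residually finite, and $\wh G=\wh\Gamma$, then $G$ is the fundamental group of a surface bundle over the circle.
\end{thm}

Let $H$ and $H'$ be the maximal torsion-free abelian quotients of $\Gamma$ and $G$. They are two lattices in the same group $\wh H$, and they need not be proportional. We call $h\in H$ \emph{straight} if $\mu h\in H'\otimes\Q$ for some unit $\mu\in\wh\Z^\times$.

\subsection{Periodic orbits}

We shall show that enough classes are straight. The use of twisted Lefschetz numbers for this purpose is due to Liu \cite{Liu}, in the case when both groups are hyperbolic 3-manifold groups; see also \cite{Ha}.

Let $\gamma$ be a conjugacy class with $\phi_0(\gamma)=m>0$. We write $\ind(\gamma)$ for the sum of the indices of the fixed points of $f^m$ whose orbits under the suspension flow represent $\gamma$. For each $m$, only finitely many of these numbers are non-zero. With suitable orientation conventions, the twisted Lefschetz formula \cite{Ji} states that
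\begin{equation}\label{e:Lefschetz}
\sum_i(-1)^i\tr\bigl(t^m\mid H^i(\pi,V)\bigr)=\sum_{\phi_0(\gamma)=m}\ind(\gamma)\tr V(\gamma)
\end{equation}
for every finite-dimensional representation $V$ of $\Gamma$. By \cite{JG}, $\ind(\gamma)\neq0$ if $\gamma$ is the fibre of a Seifert-fibred piece or a periodic orbit in the interior of a hyperbolic piece.

\begin{lem}\label{l:semigroup}
If $\Gamma_v$ is hyperbolic then it is generated, as a group, by a subsemigroup on which $\phi_0>0$ and $\ind\neq0$.
\end{lem}
\begin{pf}
The group $\Gamma_v$ acts on the universal cover of the interior of $S_v$, by lifts of powers of $f$. Fix a non-singular rectangle $R$ for the invariant foliations. Let $\Gamma^+$ be the set of $\gamma$ such that $\phi_0(\gamma)>0$ and $\gamma R$ \emph{crosses} $R$, meaning that their intersection has the full width of $R$ and the full height of $\gamma R$. This is a semigroup, and each of its elements fixes a point of $R$.

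Let $x$ be a point whose image in $S_v$ has dense forward and backward orbits. Then $x$ is near the centre of translates $\gamma R$ with $\phi_0(\gamma)$ arbitrarily large of either sign. So the union of the interiors of the translates of $R$ contains both leaves through $x$. Such points are dense, so this union is connected. If the interiors of $\alpha R$ and $\beta R$ meet, we may choose $x$ in both, and then some $\gamma R$ crosses both. So $\alpha^{-1}\beta\in\langle\Gamma^+\rangle$, and the lemma follows by connectedness.
\end{pf}

\begin{prop}\label{p:straight}
If $\ind(\gamma)\neq0$ then the class $h$ of $\gamma$ in $H$ is straight.
\end{prop}
\begin{pf}
Let $V$ be a representation of $\Gamma$ over $\overline\Q$ with finite image. Let $T$ and $T'$ be the tori of characters of $H$ and $H'$, and put
\[
Z=\{\chi\in T\mid\dim Z^1(\Gamma,V\otimes\chi)>\dim V\}.
\]
Define $Z'\subset T'$ likewise, using $G$. Both sets are Zariski closed.

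Outside a subset of $T$ of dimension at most one, $H^0(\pi,V\otimes\chi)$ and $H^2(\pi,V\otimes\chi)$ vanish. There $\det(1-t\mid H^1(\pi,V\otimes\chi))$ is a regular function of $\chi$ with zero set $Z$. As $\dim T\geq3$, it extends to a Laurent polynomial $\Delta\in\overline\Q[H]$. By (\ref{e:Lefschetz}), $\Delta-1$ is supported where $\phi_0>0$, and
\[
\log\Delta=\sum_{\gamma'}\frac{\ind(\gamma')}{\phi_0(\gamma')}\tr V(\gamma')\,[\gamma'].
\]
Finitely many conjugacy classes contribute to the coefficient of $h$. By conjugacy separability we can choose $V$ so that this coefficient is non-zero. Now $\log\Delta$ is the sum of the logarithms of the irreducible factors of $\Delta$, each normalized to have lowest term $1$. So there is an irreducible factor $P$ such that $h$ lies in the subgroup $U\subset H$ generated by the support of $P$. The hypersurface $Y=\{P=0\}$ is a component of $Z$.

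Embed $\overline\Q$ in $\overline\Q_p$, where $p$ is so large that the coefficients of $P$ are units and its reduction is irreducible over $\overline\F_p$. The characters with values in $\overline\Z_p^\times$ extend to $\wh H$. They form a group $T_0$ that is open in both $T(\overline\Q_p)$ and $T'(\overline\Q_p)$, and $Z\cap T_0=Z'\cap T_0$. Local logarithmic coordinates for $T$ and $T'$ differ by a fixed linear map, so the two tori have the same invariant vector fields.

In suitable logarithmic coordinates, $Y$ is generically the graph of an analytic function $F$. By implicit differentiation, the partial derivatives $F_\alpha$ of positive order are rational functions on $Y$. If all the $F_\alpha$ agree at two points then the ratio of these points stabilizes $Y$, and so is trivial on $U$. Therefore the function $\chi\mapsto\chi(h)$ on $Y$ is a rational expression in finitely many of the $F_\alpha$.

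Consider the points of $Y\cap T_0$ at which this expression is defined and at which $Z$ and $Z'$ are smooth. They are dense in $Y\cap T_0$. Near any one of them, $Y$ coincides with one of the finitely many components $Y'$ of $Z'$. The $F_\alpha$ are also rational functions on $Y'$. So near that point $\chi(h)=r_{Y'}(\chi)$, where $r_{Y'}$ is a rational function on $Y'$ that depends only on $Y'$.

\medskip
{\it Case 1.} The group $U$ has rank one. We may take $h$ to be primitive, so that $Y$ is a level set of $\chi(h)$ and $F$ is affine. Then each $Y'$ that occurs is a level set of $\chi(h')$, for a primitive $h'\in H'$ proportional to $h$ in $H\otimes\Z_p$. This determines $h'$ up to sign. So $\chi(h')$ takes finitely many values on $Y\cap T_0$, which is a coset of the divisible group $\{\chi\in T_0\mid\chi(h)=1\}$. That group therefore kills $h'$. Hence $h'=\mu h$ for some $\mu\in\wh\Z$, and $\mu$ is a unit because $h'$ is primitive.

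\medskip
{\it Case 2.} The group $U$ has rank at least two. Then $F$ is not affine, so no non-trivial element of $H'$ is constant on $Y'$. Let $(h'_i)$ be a basis of $H'$, and write the $p$-component of $h$ as $\sum a_ih_i'$ with $a_i\in\Z_p$. On $Y'$ we have
\[
d\log r_{Y'}=\sum a_i\,d\log\chi(h'_i).
\]
The divisors of the functions $\chi(h'_i)$ on a normal projective model of $Y'$ are linearly independent. Taking residues, we find that the $a_i$ are rational. So there are $m>0$ and $h'\in H'$ such that $e=mh-h'\in\wh H$ has trivial $p$-component. The function $r_{Y'}^m/\chi(h')$ is constant on each $Y'$, so $\chi(e)$ takes finitely many values on $Y\cap T_0$. These values are roots of unity, so a non-zero multiple of $e$ is killed by all of $Y\cap T_0$.

The smooth points of the reduction of $Y$ lift to $Y\cap T_0$. They form an irreducible variety that lies in no coset of a proper algebraic subgroup, so they generate $T(\overline\F_p)$. Hence the prime-to-$p$ part of $e$ is also trivial, and $mh=h'$.
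\end{pf}

\subsection{Proof of Theorem \ref{t:fibred}}

\begin{pfof}{Theorem \ref{t:fibred}}
Let $U_v\subset H$ be the image of $\Gamma_v$ if the piece is hyperbolic, and the subgroup generated by the fibre otherwise. We claim that $\mu_vU_v\subset H'\otimes\Q$ for a single unit $\mu_v$. By Lemma \ref{l:semigroup} and Proposition \ref{p:straight}, $U_v$ is generated by a semigroup of non-zero straight classes. Suppose that $a$ and $b$ are independent elements of this semigroup, and that $\mu a$, $\nu b$ and $\lambda(a+b)$ lie in $H'\otimes\Q$. Then $\lambda/\mu$ and $\lambda/\nu$ are rational, so $\mu=\pm\nu$. The claim follows.

Following an idea of \cite{Liu}, choose a $\Q$-linear map $\epsilon:\wh\Z\otimes\Q\to\Q$ that is non-zero on every $\mu_v$, and let $\phi$ be the restriction of $\epsilon\circ\wh\phi_0$ to $G$. After scaling $\epsilon$, it is an epimorphism to $\Z$. On $U_v$ we have
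\[
\wh\phi=\epsilon(\mu_v)\mu_v^{-1}\phi_0.
\]

It remains to identify $\Pi=\ker\wh\phi$. Every JSJ torus has open image under $\wh\phi$, so $\Pi$ acts on the profinite JSJ tree with finite quotient. It is therefore the fundamental group of a finite graph of profinite groups \cite[Section 6.6]{Ri}. For a hyperbolic piece, $\Pi\cap\wh\Gamma_v=\wh{\pi_1(S_v)}$. For a Seifert-fibred piece, projection along the fibre identifies $\Pi\cap\wh\Gamma_v$ with an open subgroup of $\wh{\pi_1(S_v)}$. Thus the vertex groups of $\Pi$ are the completed fundamental groups of compact, oriented surfaces $\Sigma_x$ of negative Euler characteristic. Each edge $e$ identifies one boundary element with the $(-u_e)$th power of another, for some $u_e\in\wh\Z^\times$. Let $\Sigma$ be the closed surface obtained by gluing the $\Sigma_x$ in the same pattern.

By the Mayer--Vietoris sequence, $H^2(\Pi,\Z/n)$ is generated over $\Z/n$ by one class for each vertex, and the classes at the ends of $e$ differ by the factor $u_e$. By the Wang sequence it surjects onto $H^3(\wh\Gamma,\Z/n)=\Z/n$. As this holds for all $n$, the product of the $u_e$ around any loop is $1$.

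For a finite group $Q$, the Frobenius formula and the orthogonality relations give
\[
|\Hom(\Pi,Q)|=|Q|\sum_{(\rho_x)}\prod_x\bigl(|Q|/\rho_x(1)\bigr)^{-\chi(\Sigma_x)}.
\]
The sum is over families of irreducible characters in which the characters at the ends of $e$ differ by the Galois automorphism $u_e$. By the previous paragraph, one member of the family can be chosen freely and determines the rest. So $|\Hom(\Pi,Q)|=|\Hom(\pi_1(\Sigma),Q)|$ for every $Q$, and hence $\Pi\cong\wh{\pi_1(\Sigma)}$.

By Theorem \ref{t:surface}, $G\cong\pi_1(\Sigma)\rtimes\Z$. The Dehn--Nielsen theorem completes the proof.
\end{pfof}

\section{Graph manifolds}\label{s:graph}

\begin{defn}
An orientable graph manifold is \emph{plain} if each piece is a product $\Sigma_v\times S^1$, with $\Sigma_v$ orientable of genus $g_v\geq2$, and each JSJ torus joins two different pieces whose fibres $f_v$ and $f_w$ generate its fundamental group.
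\end{defn}

Every graph manifold has a plain finite cover \cite[Lemma 2.1]{KL}. In this section $M$ is a plain graph manifold with JSJ graph $X$, and $\Gamma=\pi_1(M)$ has vertex groups $\Gamma_v$ and edge groups $\Gamma_e$. As before, $G$ is finitely generated and residually finite, and $\wh G=\wh\Gamma$.

\subsection{Killing the fibres}

In this subsection we also allow $M$ to be an orientable circle bundle over a closed, orientable surface of genus at least two, in which case $X$ is a point.

The quotient $\Lambda$ of $\Gamma$ by the normal closure of the fibres is a nodal group. It is the free product of $\pi_1(X)$ and the fundamental groups $\Lambda_v$ of the capped-off surfaces $\Sigma_v$. Put
\[
b=-\chi(\Lambda)=\sum_v(2g_v-2)+|E(X)|,
\]
so that $\Lambda$ has a presentation of deficiency $b+1$. The representations of $\Gamma$ that factor through $\Lambda$ can be recognized by their cohomology.

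\begin{lem}\label{l:bound}
Let $V$ be an $n$-dimensional representation of $\Gamma$ over a field, whose restriction to each $\Gamma_v$ has no trivial composition factor. If some fibre acts non-trivially then $\dim H^1(\Gamma,V)<bn$.
\end{lem}
\begin{pf}
Let $c_v$ be the codimension of the fixed space $V^{f_v}$. By hypothesis, $H^0(\Gamma_v,V)=0$, and $H^1(\Gamma_v,V)=H^1(\Sigma_v,V^{f_v})$ has dimension $|\chi(\Sigma_v)|(n-c_v)$. This space surjects onto $H^1(\partial\Sigma_v,V^{f_v})$. So the image of $\bigoplus_vH^1(\Gamma_v,V)$ in $\bigoplus_eH^1(\Gamma_e,V)$ is a direct sum of subspaces $L_e$. If $e$ joins $v$ and $w$ then $L_e$ is spanned by the cocycles that vanish on $f_v$ or on $f_w$. Hence
\[
\dim L_e\geq(n-c_v)+(n-c_w)-(n-\dim V^{\Gamma_e}).
\]
The Mayer--Vietoris sequence now gives
\begin{align*}
\dim H^1(\Gamma,V)&=\sum_v|\chi(\Sigma_v)|(n-c_v)+\sum_e(\dim V^{\Gamma_e}-\dim L_e)\\
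&\leq bn-\sum_v(2g_v-2)c_v,
\end{align*}
as required.
\end{pf}

Let $P$ be the pro-2 completion of $\Lambda$, and let $L$ be the image of $G$ in $P$. Then $L$ is residually torsion-free nilpotent. The point count in the next proof adapts an argument of Jaikin-Zapirain \cite{JZ23}.

\begin{prop}\label{p:quotient}
The maps $\wh G\to\wh L$ and $\wh\Gamma\to\wh\Lambda$ have the same kernel. In particular, $\wh L=\wh\Lambda$.
\end{prop}
\begin{pf}
For an open normal subgroup $P_i$ of $P$ we have $b_1(L\cap P_i)\geq b[P:P_i]$. As $L$ is finitely generated, it follows that $b_1^{(2)}(L)\geq b$ \cite{LO}. Let $L_1$ be a normal subgroup of finite index $n$ in $L$, and let $V=\mathbb C[L/L_1]$. Over $\mathbb C$, the division ring of Theorem \ref{t:universal} computes $L^2$-Betti numbers. So item 2 of that theorem gives
\[
\dim H^1(G,V\otimes\chi)\geq\dim H^1(L_1,\chi)\geq b_1^{(2)}(L_1)\geq bn
\]
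for every character $\chi$ of $L$. Choose a character of $P$ whose restriction to each $\Gamma_v$ has order greater than $n$. By Lemma \ref{l:bound}, the fibres act trivially on $V$. Thus $\wh G\to\wh L$ factors through $\wh\Lambda$.

For the converse, fix $n$. Let $\mathcal X\subset\Hom(G,SL_n)$ be the closed subscheme, defined over $\Z$, of those $V$ such that
\[
\dim Z^1(G,V\otimes\chi)\geq(b+1)n
\]
for every character $\chi$ of the torsion-free abelianization of $L$. It is enough to check characters of finite order, which factor through $\wh\Lambda$. So $\mathcal X$ contains the continuous representations of $\wh\Lambda$ over finite and 2-adic fields. By Lemma \ref{l:bound}, with $\chi$ chosen as before,
\[
\mathcal X(\F_q)=\Hom(\Lambda,SL_n(\F_q))
\]
for all odd $q$. In characteristic zero, $\Hom(\Lambda,SL_n)$ is geometrically irreducible \cite{RBC}, of dimension $d$ say. By the Lang--Weil estimates, $\mathcal X$ has dimension $d$ in characteristic zero, and has just one geometric component $\mathcal X_0$ of that dimension.

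The smooth points are dense in $\Hom(\Lambda,SL_n(\overline\Z_2))$. On a small ball around such a point, the representations are given by a single representation over a ring of integral power series in $d$ variables. This ring is profinite, so the representation extends to $\wh\Lambda$ and restricts to $G$. We obtain an analytic map from the ball to $\mathcal X$, which is an immersion because $G$ is dense. The Zariski closure of its image is therefore $\mathcal X_0$.

Let $r\in\ker(G\to L)$. Representations near the trivial one have pro-2 image, and so kill $r$. Hence $r$ is trivial on $\mathcal X_0$, and so under every representation $\wh\Lambda\to SL_n(\Z_2)$. As $n$ is arbitrary, $r$ is trivial in $\wh\Lambda$.
\end{pf}

This already deals with circle bundles.

\begin{prop}\label{p:circle}
If $M$ is a circle bundle as above then $G$ is a central extension of a surface group by $\Z$.
\end{prop}
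\begin{pf}
By Proposition \ref{p:quotient} and Theorem \ref{t:surface}, applied to $L\times\Z$, the group $L$ is a surface group. The kernel $Z$ of $G\to L$ is dense in the centre $\wh\Z$ of $\wh\Gamma$. It is central and $L$ is finitely presented, so $Z$ is finitely generated. Because $L$ is good, $\wh Z$ embeds in $\wh G$ \cite[I.2.6]{Se}. Hence $Z\cong\Z$.
\end{pf}

\subsection{Free products}

We return to a plain graph manifold. For even $n$, let $\Gamma_n$ be the quotient of $\Gamma$ by the normal closure of the elements $f_v^n$. It is the fundamental group of a graph of groups over $X$. The edge groups are $(\Z/n)^2$, and each vertex group is the product of $\Z/n$ and a cocompact Fuchsian group with cone points of order $n$. Let $G_n$ be the image of $G$ in $\wh\Gamma_n$.

Now let $\Lambda$ be a torsion-free normal subgroup of finite index in $\Gamma_n$. Its preimage $N\subset\Gamma$ is the group of a plain graph manifold, with graph $X_N$ say, and $\Lambda$ is obtained from $N$ by killing the fibres. So we can apply Proposition \ref{p:quotient} to $N$. It shows that $\wh G_n=\wh\Gamma_n$, and that $L=G_n\cap\wh\Lambda$ is a residually nilpotent group with $\wh L=\wh\Lambda$. Thus Section \ref{s:fractions} applies to $L$.

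Identifying all the fibres of $N$ with a single central involution gives a central extension of $\Lambda$ by $\Z/2$. This extension is residually finite, so after shrinking $\Lambda$ we may assume that it splits. There is then a homomorphism $\alpha:N\to\Z/2$ that is non-trivial on every fibre.

\begin{prop}\label{p:nodal}
The group $L$ is nodal. The closures of its surface factors are, up to conjugacy in $\wh\Lambda$, the closures of the surface factors $\Lambda_v$ of $\Lambda$, each occurring once.
\end{prop}
\begin{pf}
Let $\Delta$ be the image of $\ker\alpha$ in $\Gamma_{2n}$. It is the fundamental group of a graph of groups over $X_N$, in which the vertex groups are Fuchsian and the edge groups are their cone groups, all of order two. In other words, there is a closed, orientable surface $\Sigma$, with disjoint simple closed curves $c_e$ indexed by the edges of $X_N$, such that
\[
\Delta=\pi_1(\Sigma)/\langle\!\langle c_e^2\rangle\!\rangle,\qquad \Lambda=\pi_1(\Sigma)/\langle\!\langle c_e\rangle\!\rangle.
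\]
Put $D=G_{2n}\cap\wh\Delta$. Then $\wh D=\wh\Delta$, and $D$ surjects onto $L$. Let $k=\F_2$, and choose $\sigma\in H_2(D,k)$ with the same image as $[\Sigma]$ in $H_2(\wh\Delta,k)$. For a $kL$-module $V$, consider
\[
\kappa:H^1(L,V)\to H^1(D,V)\stackrel{\cap\sigma}{\longrightarrow}H_1(D,V).
\]

Suppose that $V$ is finite. As the characteristic is two, $H_1(\Sigma,V)=H_1(\Delta,V)$, and $\kappa$ is the restriction of Poincar\'e duality for $\Sigma$ to $H^1(\Lambda,V)$. So $\kappa$ is injective. The kernel $J(V)$ of $H_1(D,V)\to H_1(L,V)$ is spanned by classes carried by the curves $c_e$. Their duals vanish on all of these curves, so $J(V)$ lies in the image of $\kappa$. On the other hand, $J(V)$ is spanned by the cycles $[r]\otimes w$ with $r\in\ker(D\to L)$ and $w\in V$.

Fix such an $r$, and use the notation of Section \ref{s:fractions} for $L$. Over the Noetherian ring $B_c$, the source and target of $\kappa$ are computed by complexes of finitely generated free modules. By passing to the limit over finite quotients and using faithful flatness, we see that $\kappa$ is injective for $V=B_c$, and that $[r]\otimes1=\kappa(y_c)$ for some cocycle $y_c:L\to B_c$. By Ore localization, $\kappa$ is also injective for $V=\D_c$.

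Finitely many relators of $L$ and $D$ suffice to compute the source and target of $\kappa$ over $\D$. By Theorem \ref{t:universal}, the same relators suffice over $\D_c$ for large $c$. So the equation $\kappa(z)=[r]\otimes1$ is a finite linear system over $A$. It is soluble over every $\D_c$ with $c$ large, and hence has a solution $z$ over $\D$. By injectivity, $z_c$ is cohomologous to $y_c$ in $\D_c$. Proposition \ref{p:descent} now gives a cocycle $z_r:L\to A$ whose specializations are cohomologous to the $y_c$ in $\wh B_c$.

Let $\chi:\wh\Lambda\to\F_4^\times$ be a character that is non-trivial on every $\Lambda_v$. The images under $\kappa$ of the cocycles $\chi\circ z_r$ span $J(\chi)$, which has dimension $|\chi(\Sigma)|-|\chi(\Lambda)|=|E(X_N)|$. Let $L=L_1*\cdots*L_m$ be a Grushko decomposition, so that each $L_i$ is one-ended or infinite cyclic. Each $z_r$ is a coboundary on every one-ended factor. The classes in $H^1(L,\chi)$ with this property span a space of dimension at most $m-1$. Therefore
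\begin{equation}\label{e:count}
m\geq|E(X_N)|+1=|V(X_N)|+b_1(X_N).
\end{equation}

By Theorem \ref{t:WZ} (1), each $\wh\Lambda_v$ is conjugate into some $\wh L_i$. At most $|V(X_N)|$ factors arise in this way, and their first Betti numbers sum to at least $\sum_vb_1(\Lambda_v)$. Every factor has positive first Betti number, so there are at most $b_1(X_N)$ other factors. By (\ref{e:count}), both bounds on the number of factors are attained.

Each factor $\wh L_i$ of the first kind retracts onto its conjugate of $\wh\Lambda_v$, because $\wh\Lambda$ does, and each of the others surjects onto $\wh\Z$. These maps combine to give an epimorphism $\wh L\to\wh\Lambda$, which is injective by the Hopf property. So each $\wh L_i$ is a conjugate of some $\wh\Lambda_v$, or is procyclic. In the first case $L_i$ is a surface group, by Theorem \ref{t:surface}.
\end{pf}

\subsection{Actions on trees}

Let $\wh S$ and $\wh S_n$ be the standard profinite trees of $\wh\Gamma$ and $\wh\Gamma_n$. From now on $n$ runs through the even factorials, so that $\wh\Gamma=\varprojlim\wh\Gamma_n$ and $\wh S=\varprojlim\wh S_n$. Distances in these trees are measured in the underlying abstract graphs, whose components are trees.

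\begin{lem}\label{l:trees}
There is an abstract subtree $S_n\subset\wh S_n$ on which $G_n$ acts 2-acylindrically, with quotient $X$. The stabilizers of its vertices and edges in $G_n$ are dense in their stabilizers in $\wh\Gamma_n$, and the vertex stabilizers are virtually surface groups.
\end{lem}
\begin{pf}
By Theorem \ref{t:BZ}, the cone groups of a cocompact Fuchsian group form a malnormal family in its completion. So the stabilizers of two edges of $\wh S_n$ at a common vertex meet in the subgroup generated by the fibre. The fibres at the ends of an edge generate subgroups with trivial intersection, so arcs of length three have trivial stabilizers.

For an edge $e$ of $\wh S_n$, let $\tau_e$ be the involution $(f_vf_w)^{n/2}$ in its stabilizer. It fixes no edge adjacent to $e$. By Theorem \ref{t:BZ}, applied to $\Gamma_n$, its centralizer is the stabilizer of $e$.

Call a vertex \emph{discrete} if its stabilizer in $\wh\Lambda$ is the closure of a surface factor of $L$, or of an $L$-conjugate of one. This notion is invariant under $G_n$. By Proposition \ref{p:nodal}, each $\wh\Lambda$-orbit of vertices contains exactly one $L$-orbit of discrete vertices. Since $\wh\Gamma_n=G_n\wh\Lambda$, there is exactly one $G_n$-orbit of discrete vertices over each vertex of $X$. For the same reason, the stabilizer of a discrete vertex in $G_n$ is virtually a surface group whose completion is the full stabilizer.

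Call an edge $e$ \emph{discrete} if $\tau_e\in G_n$. We now apply Theorem \ref{t:BZ} to $G_n$ and to its vertex stabilizers. It shows that the stabilizer of a discrete edge lies in $G_n$, that the discrete edges over an edge of $X$ form a single $G_n$-orbit, and that each discrete vertex meets a discrete edge over every incident edge of $X$. So the ends of a discrete edge are discrete, and the discrete vertices and edges form a forest $S_n$ with $G_n\backslash S_n=X$.

The stabilizer of a component of $S_n$ is finitely generated. Let $U$ be an open subgroup of $\wh\Gamma_n$ that contains it. Then $U$ contains the full stabilizers of the vertices of the component. The image of the component in the connected finite graph $U\backslash\wh S_n$ is thus a copy of $X$ that contains every edge at each of its vertices. It follows that $U=\wh\Gamma_n$. As $G_n$ is subgroup separable, the stabilizer of the component is $G_n$, and $S_n$ is connected.
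\end{pf}

The next step uses Sela's limiting argument for acylindrical actions \cite{Sel}.

\begin{prop}\label{p:bounded}
The group $G$ preserves a component of the abstract graph $\wh S$.
\end{prop}
\begin{pf}
Fix a finite generating set of $G$. Let $\lambda_n$ be the least number such that some vertex of $S_n$ is moved at most $\lambda_n$ by every generator. The corresponding condition on a vertex of $\wh S_n$ is closed. So if $\lambda_n$ has a bounded subsequence then, by compactness, some vertex of $\wh S$ is moved a finite distance by every generator, and we are done.

Suppose that $\lambda_n\to\infty$. A subsequence of the rescaled trees $S_n/\lambda_n$ then gives a non-trivial, minimal action of the torsion-free group $G$ on a real tree. Suppose that $g\neq1$ fixes an arc $I$. For large $n$, the image of $g$ in $G_n$ is non-trivial. By acylindricity $g$ is hyperbolic on $S_n$, with translation length $o(\lambda_n)$, and its axis approximates $I$. In particular, tripod stabilizers are trivial.

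If an element $g$ is hyperbolic on $S_n$ for all large $n$ then its centralizer $C(g)$ is infinite cyclic. Indeed, the image of $C(g)$ in $G_n$ acts faithfully by translations on the axis, and the epimorphisms between these images are isomorphisms. For $g$ and $I$ as above, the stabilizer of $I$ is exactly $C(g)$. For if $h$ fixes $I$ then $[g,h]$ fixes long arcs in $S_n$, while a generator of $C(g)$ has the same axis as $g$ and no larger translation length. So arcs with non-trivial stabilizers are stable.

By \cite[Main Theorem]{Gu}, either $G$ is a non-trivial free product, or the real tree is a graph of simplicial, surface and axial actions. An axial piece would give two elements translating along a line by rationally independent amounts. They would commute, by acylindricity, which contradicts the previous paragraph. A surface piece gives a splitting along a simple closed curve, and if all the pieces are simplicial then $G$ splits over an arc stabilizer. In every case $G$ splits non-trivially over a subgroup $C$ that is trivial, or is generated by an element $g$ that is hyperbolic on $S_n$ for large $n$.

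The subgroup $C$ is separable, because $C(g)$ is separable and embeds in the subgroup separable group $G_n$. So the splitting remains non-trivial when its vertex and edge groups are replaced by their images in a large finite quotient of $G$. Passing to the limit, $\wh G$ acts on a profinite tree with procyclic, torsion-free edge stabilizers and no fixed vertex. This contradicts Theorem \ref{t:WZ} (1).
\end{pf}

Let $S\subset\wh S$ be a minimal $G$-invariant abstract subtree. As $G$ is finitely generated, $G\backslash S$ is finite.

\begin{prop}\label{p:JSJ}
We have $G\backslash S=X$, and the stabilizer in $G$ of each vertex and edge of $S$ is dense in its stabilizer in $\wh\Gamma$.
\end{prop}
\begin{pf}
In the graph of groups $G\backslash S$, replace each group by its image in $G_n$. Let $G'_n$ be the resulting fundamental group and $S'_n$ its Bass--Serre tree. There are epimorphisms $G\to G'_n\to G_n$. The edge groups of $G'_n$ are finite, so its vertex groups are finitely generated subgroups of $G_n$. Hence the preimage $L'\subset G_n'$ of $L$ is a nodal group.

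The image of $f_v^n$ under $\wh\Gamma\to\wh{G'_n}$ lies in $\wh{L'}$. It is central in a closed subgroup that surjects onto a profinite surface group, and so has non-abelian Sylow $p$-subgroups for all $p$. By Theorem \ref{t:WZ} (2), this image is trivial. Therefore $\wh{G'_n}=\wh\Gamma_n$ and $G'_n=G_n$. The map $S\to\wh S_n$ now factors through a $G_n$-equivariant map $j:S'_n\to\wh S_n$.

The stabilizer in $G_n$ of a vertex $x$ of $S_n$ is one-ended. So it fixes a unique vertex $i(x)$ of $S'_n$, and $j(i(x))=x$. Every other vertex $y$ of $S'_n$ has finite stabilizer. Indeed, its stabilizer fixes the vertex $x$ of $S_n$ nearest to $j(y)$, and hence fixes $i(x)$ as well as $y$.

Let $e$ be an edge of $S_n$, with ends $x$ and $x'$ and stabilizer $E$. We claim that, if $n$ is large, then $i(x)$ and $i(x')$ are adjacent. The arc between them is fixed by $E$, and in particular by $\tau_e$, so $j$ maps each of its edges to $e$. Suppose that it has an interior vertex $y$. The stabilizer of $y$ is finite and contains $E$. It is equal to $E$, because a finite subgroup of the completion of a Fuchsian group is conjugate into a cone group \cite[Theorem 5.1]{BCR}. So the two edges of the arc at $y$ are fixed by the whole stabilizer of $y$.

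Choose, independently of $n$, representatives of the $G$-orbits of vertices of $S$, and at each of them representatives of the orbits of incident edges under its stabilizer. After a translation, the two edges at $y$ are the images of two distinct members of this finite list. But for large $n$, distinct members have distinct images in $\wh S_n$. This proves the claim.

So $i$ embeds $S_n$ as an invariant subtree of $S'_n$. The tree $S$ has no leaves, so neither does $S'_n$ for large $n$. As the action is cocompact, $S'_n=i(S_n)$. Thus $G\backslash S=X$, and the stabilizers in $G$ surject onto those in $G_n$ for all large $n$. The proposition follows from Lemma \ref{l:trees}.
\end{pf}

\subsection{Proof of Theorem \ref{t:main}}

It remains to identify the vertex and edge groups.

\begin{thm}\label{t:graph}
If $M$ is a plain graph manifold then $G$ is the fundamental group of a graph manifold.
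\end{thm}
\begin{pf}
Let $G_v$ and $G_e$ be the vertex and edge groups given by Proposition \ref{p:JSJ}.

We first note that $\Gamma_e$ embeds in $\Gamma/\gamma_3\Gamma$. Send the fibres to arbitrary central elements of the rational Heisenberg group. This defines a homomorphism on each torus. It extends over each piece, because $g_v>0$ and every central element is a commutator. As the two ends of $e$ are distinct, these homomorphisms separate the elements of $\Gamma_e$.

Hence $G_e$ embeds in the finitely generated nilpotent group $G/\gamma_3G$. So $G_e$ is finitely generated and $G$ induces its full profinite topology. Therefore $\wh G_e\cong\wh\Gamma_e$ and $G_e\cong\Z^2$, and the groups $G_v$ are finitely generated.

Given a finite quotient $q_v$ of $G_v$, choose a finite quotient $q$ of $G$ such that $G_e\cap\ker q\subset\ker q_v$ for all incident edges $e$. Applying $(q_v,q)$ at $v$ and $q$ elsewhere gives a graph of finite groups, whose fundamental group is residually finite. So $G$ induces the full profinite topology on $G_v$. Thus $\wh G_v\cong\wh\Gamma_v$, by an isomorphism that respects the edge groups up to conjugacy.

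Let $D_v$ be the double of $G_v$ along its incident edge groups. It is residually finite, because these subgroups are separable. It has the same completion as the group of the double of $\Sigma_v\times S^1$. By Proposition \ref{p:circle}, $D_v$ has an infinite cyclic centre $Z$, and $D_v/Z$ is a surface group. The centre acts trivially on the Bass--Serre tree of the double, so $D_v/Z$ splits over the cyclic groups $G_e/Z$. Every such splitting of a surface group is dual to a system of simple closed curves \cite{ZVC}. So $G_v/Z$ is the fundamental group of a compact surface $\Sigma'_v$ with boundary subgroups $G_e/Z$. It is free, so $G_v$ is the fundamental group of $\Sigma'_v\times S^1$, with boundary subgroups $G_e$.

Every isomorphism between the fundamental groups of two tori is induced by a homeomorphism. Gluing the manifolds $\Sigma'_v\times S^1$ accordingly gives a graph manifold with fundamental group $G$.
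\end{pf}

We can now prove the main theorem and its corollaries.

\begin{pfof}{Theorem \ref{t:main}}
The group $G$ is torsion-free, because $\wh{\pi_1(M)}$ is. By Zimmermann's realization theorem \cite{Zi}, a torsion-free finite extension of the fundamental group of a closed, orientable Haken manifold is the fundamental group of a closed, aspherical 3-manifold. So it suffices to show that $G$ is virtually the group of a closed Haken manifold, and we are free to replace $M$ by a finite cover.

If $M$ has a hyperbolic piece then it has a finite cover that fibres over the circle and has $b_1\geq3$ \cite{Ag,PW}, and Theorem \ref{t:fibred} applies. Otherwise, by geometrization, $M$ is finitely covered by a plain graph manifold, a circle bundle over a hyperbolic surface, or a torus bundle. The first two cases are covered by Theorem \ref{t:graph} and Proposition \ref{p:circle}. In the last case $G$ is polycyclic \cite{SW}, of Hirsch length three, and so is virtually the group of a torus bundle.
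\end{pfof}

\begin{pfof}{Corollaries \ref{c:finite} and \ref{c:rigid}}
By Theorem \ref{t:main}, every group in the genus of $\pi_1(M)$ is the fundamental group of a closed, aspherical 3-manifold $M'$. By goodness $H^3(M',\F_3)\neq0$, so $M'$ is orientable. Only finitely many closed, orientable 3-manifolds have fundamental groups with a given profinite completion \cite{Xu25}. If $M$ is a graph manifold whose JSJ graph is not bipartite then $M$ is the only one \cite{Wi18}.
\end{pfof}

\begin{thebibliography}{99}\small

\bibitem{Ag} I.~Agol, The virtual Haken conjecture, \emph{Doc. Math.} 18 (2013).

\bibitem{AFW} M.~Aschenbrenner, S.~Friedl and H.~Wilton, \emph{3-manifold groups}, European Mathematical Society, 2015.

\bibitem{BE} R.~Bieri and B.~Eckmann, Finiteness properties of duality groups, \emph{Comment. Math. Helv.} 49 (1974).

\bibitem{BZ} M.~Boggi and P.~Zalesskii, Finite subgroups of the profinite completion of good groups, \emph{Bull. London Math. Soc.} 57 (2025).

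\bibitem{Bo} B.~H.~Bowditch, Planar groups and the Seifert conjecture, \emph{J. Reine Angew. Math.} 576 (2004).

\bibitem{BCR} M.~R.~Bridson, M.~D.~E.~Conder and A.~W.~Reid, Determining Fuchsian groups by their finite quotients, \emph{Israel J. Math.} 214 (2016).

\bibitem{BMRS} M.~R.~Bridson, D.~B.~McReynolds, A.~W.~Reid and R.~Spitler, Absolute profinite rigidity and hyperbolic geometry, \emph{Ann. of Math.} 192 (2020).

\bibitem{BRS} M.~R.~Bridson, A.~W.~Reid and R.~Spitler, Absolute profinite rigidity, direct products, and finite presentability, preprint, 2023.

\bibitem{EL} A.~Eizenbud and A.~I.~Lichtman, On embedding of group rings of residually torsion free nilpotent groups into skew fields, \emph{Trans. Amer. Math. Soc.} 299 (1987).

\bibitem{FK} S.~P.~Fisher and K.~Klinge, Dimension drop in residual chains, preprint, 2024.

\bibitem{Fu} L.~Funar, Torus bundles not distinguished by TQFT invariants, \emph{Geom. Topol.} 17 (2013).

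\bibitem{Gu} V.~Guirardel, Actions of finitely generated groups on $\mathbb R$-trees, \emph{Ann. Inst. Fourier} 58 (2008).

\bibitem{HWZ} E.~Hamilton, H.~Wilton and P.~Zalesskii, Separability of double cosets and conjugacy classes in 3-manifold groups, \emph{J. London Math. Soc.} 87 (2013).

\bibitem{Ha} L.~Hanany, Regularity of profinite isomorphisms of hyperbolic 3-manifolds, arXiv:2607.04530.

\bibitem{He} J.~Hempel, Some 3-manifold groups with the same finite quotients, preprint, 2014.

\bibitem{JZ21} A.~Jaikin-Zapirain, The universality of Hughes-free division rings, \emph{Selecta Math.} 27 (2021).

\bibitem{JZ23} A.~Jaikin-Zapirain, The finite and solvable genus of finitely generated free and surface groups, \emph{Res. Math. Sci.} 10 (2023).

\bibitem{JM} A.~Jaikin-Zapirain and I.~Morales, Prosolvable rigidity of surface groups, preprint, 2023.

\bibitem{Ja} A.~V.~Jategaonkar, Integral group rings of polycyclic-by-finite groups, \emph{J. Pure Appl. Algebra} 4 (1974).

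\bibitem{Ji} B.~Jiang, Estimation of the number of periodic orbits, \emph{Pacific J. Math.} 172 (1996).

\bibitem{JG} B.~Jiang and J.~Guo, Fixed points of surface diffeomorphisms, \emph{Pacific J. Math.} 160 (1993).

\bibitem{KL} M.~Kapovich and B.~Leeb, 3-manifold groups and nonpositive curvature, \emph{Geom. Funct. Anal.} 8 (1998).

\bibitem{Ki} D.~Kielak, Residually finite rationally solvable groups and virtual fibring, \emph{J. Amer. Math. Soc.} 33 (2020).

\bibitem{La} J.~P.~Labute, The determination of the Lie algebra associated to the lower central series of a group, \emph{Trans. Amer. Math. Soc.} 288 (1985).

\bibitem{Liu} Y.~Liu, Finite-volume hyperbolic 3-manifolds are almost determined by their finite quotient groups, \emph{Invent. Math.} 231 (2023).

\bibitem{LO} W.~L\"uck and D.~Osin, Approximating the first $L^2$-Betti number of residually finite groups, \emph{J. Topol. Anal.} 3 (2011).

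\bibitem{PW} P.~Przytycki and D.~T.~Wise, Mixed 3-manifolds are virtually special, \emph{J. Amer. Math. Soc.} 31 (2018).

\bibitem{RBC} A.~S.~Rapinchuk, V.~V.~Benyash-Krivetz and V.~I.~Chernousov, Representation varieties of the fundamental groups of compact orientable surfaces, \emph{Israel J. Math.} 93 (1996).

\bibitem{Ri} L.~Ribes, \emph{Profinite graphs and groups}, Springer, 2017.

\bibitem{Ro} J.~E.~Roseblade, Group rings of polycyclic groups, \emph{J. Pure Appl. Algebra} 3 (1973).

\bibitem{SW} G.~Sabbagh and J.~S.~Wilson, Polycyclic groups, finite images, and elementary equivalence, \emph{Arch. Math.} 57 (1991).

\bibitem{Sel} Z.~Sela, Acylindrical accessibility for groups, \emph{Invent. Math.} 129 (1997).

\bibitem{Se} J.-P.~Serre, \emph{Galois cohomology}, Springer, 1997.

\bibitem{Wi17} G.~Wilkes, Profinite rigidity for Seifert fibre spaces, \emph{Geom. Dedicata} 188 (2017).

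\bibitem{Wi18} G.~Wilkes, Profinite rigidity of graph manifolds and JSJ decompositions of 3-manifolds, \emph{J. Algebra} 502 (2018).

\bibitem{WZ10} H.~Wilton and P.~Zalesskii, Profinite properties of graph manifolds, \emph{Geom. Dedicata} 147 (2010).

\bibitem{WZ17} H.~Wilton and P.~Zalesskii, Distinguishing geometries using finite quotients, \emph{Geom. Topol.} 21 (2017).

\bibitem{WZ19} H.~Wilton and P.~Zalesskii, Profinite detection of 3-manifold decompositions, \emph{Compos. Math.} 155 (2019).

\bibitem{Xu25} X.~Xu, Profinite almost rigidity in 3-manifolds, \emph{Adv. Math.} (2025).

\bibitem{Xu26} X.~Xu, Profinite rigidity in lattices of $\mathrm{PSL}(2,\mathbb C)$, arXiv:2608.07350.

\bibitem{ZVC} H.~Zieschang, E.~Vogt and H.-D.~Coldewey, \emph{Surfaces and planar discontinuous groups}, Lecture Notes in Math. 835, Springer, 1980.

\bibitem{Zi} B.~Zimmermann, Das Nielsensche Realisierungsproblem f\"ur hinreichend gro\ss e 3-Mannigfaltigkeiten, \emph{Math. Z.} 180 (1982).

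\end{thebibliography}

\end{document}
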